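\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\MP}{\mathsf{MP}}
\newcommand{\res}{\mathbin{\upharpoonright}}

\begin{document}

\title{Forcing Mitchell's Property at Successive Cardinals}
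\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is consistent that for all $1 \le n < \omega$ simultaneously, no stationary subset of $\omega_{n+1} \cap \cof(\omega_n)$ belongs to the approachability ideal $I[\omega_{n+1}]$. This statement is equiconsistent with the existence of infinitely many greatly Mahlo cardinals. From a proper class of greatly Mahlo cardinals, we obtain the corresponding property at the double successor of every regular cardinal. The forcing combines side conditions of a single type with Cohen conditions of Easton support.
\end{abstract}

\maketitle

Shelah (\cite{shelah}) proved that for a regular uncountable cardinal $\nu$, the approachability ideal $I[\nu^+]$ contains $\nu^+ \cap \cof(<\nu)$. He asked whether it is consistent that the ideal contains no stationary subset of $\nu^+ \cap \cof(\nu)$. We call this statement \emph{Mitchell's property} at $\nu^+$, and denote it by $\MP(\nu^+)$. Mitchell (\cite{mitchell}) answered the question by forcing $\MP(\omega_2)$ from a greatly Mahlo cardinal. For this purpose he developed a method for adding clubs to $\omega_2$ with finite conditions and countable models as side conditions. The forcing for a single club was found independently by Friedman (\cite{friedman}). General frameworks for such forcing were later given by Neeman (\cite{neeman}) and, by means of adequate sets, by Krueger (\cite{adequate}). Gilton and Krueger (\cite{revisited}) used adequate sets to give a second proof of Mitchell's theorem.

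These constructions treat one cardinal at a time. Mitchell noted that his argument adapts to $\mu^{++}$ for any one regular cardinal $\mu$. But it uses a square sequence on the greatly Mahlo cardinal, so in his model of $\MP(\omega_2)$ we have that $\omega_3 \in I[\omega_3]$. Mohammadpour and Veli\v ckovi\'c (\cite{mv}) obtained $\MP(\omega_2)$ together with strong guessing model principles at $\omega_2$ and $\omega_3$, starting from two supercompact cardinals. In the introduction to that paper they point out the problem of obtaining $\MP(\omega_2)$ and $\MP(\omega_3)$ in the same model. The weaker statement $\nu^+ \notin I[\nu^+]$ is known to be consistent on long intervals of cardinals (Unger \cite{unger}). It asks for stationarily many nonapproachable points, whereas $\MP(\nu^+)$ asks that almost all points of cofinality $\nu$ be nonapproachable.

In this paper we solve the problem of successive cardinals.

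\begin{mainthm}
Let $\mu = \kappa_0$ be an infinite regular cardinal, and let $\kappa_1 < \kappa_2 < \cdots$ be greatly Mahlo cardinals above $\mu$. Then there is a $\mu$-directed closed forcing poset which forces that for all $n < \omega$, $\kappa_n = \mu^{+n}$, $2^{\kappa_n} = \kappa_{n+3}$, and $\MP(\kappa_{n+2})$ holds.
\end{mainthm}

For $\mu = \omega$ we get $\MP(\omega_n)$ for all $2 \le n < \omega$. The large cardinal hypothesis is optimal, and the values of the continuum function are the least possible. By iterating the theorem we obtain a model in which $\MP(\mu^{++})$ holds for every regular $\mu$, again from an optimal hypothesis.

\bigskip

The most important idea of the paper is a replacement for the small models in Mitchell's side conditions. In the earlier proofs these models preserve the lower cardinal $\nu$ and provide the approximation property, and most of the work goes into controlling how they overlap. Here $\nu$ is a Mahlo cardinal of the ground model. We add clubs by deleting intervals. A $\nu$-closed forcing assigns to each interval a finite Boolean formula, and Cohen forcing with Easton support below $\nu$ determines the truth value of that formula, and thereby whether the interval is deleted. In the final model the formulas are forgotten. The resulting poset factors as a product over \emph{every} partition of the set of intervals. Only one type of side condition remains, and side conditions never need to be compared. Even for $\MP(\omega_2)$ alone, this gives a new and much shorter proof.

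Several ingredients come from earlier work. Strongly generic conditions, and the plan of shooting clubs through sets of increasing Mahlo degree and then using an approximation property, are due to Mitchell \cite{mitchell}. Adding a club by deleting intervals goes back to Baumgartner and to Abraham and Shelah (see \cite{as}). Presenting a poset as a projection of the product of a Cohen forcing and a closed term forcing is Abraham's analysis (\cite{abraham}) of Mitchell's collapse (\cite{mitchell72}). Mixing of terms is a known way to prove approximation properties; see Jakob \cite{jakob} for a general treatment.

Sections 1--4 develop the forcing poset for adding clubs. Section 5 adds the stationary sets through which the clubs will pass. In Sections 6 and 7 we take a product of these posets and prove the Main Theorem. Section 8 contains the equiconsistency results and applications to other cardinals.

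\section{Background and Notation}

Inaccessible means strongly inaccessible. A forcing poset is \emph{$\theta$-closed} if descending sequences of length less than $\theta$ have lower bounds, and similarly for directed closure. We allow forcing posets to be preorders.

\begin{definition}
Let $\nu$ be regular and uncountable, let $\kappa = \nu^+$, and let $\vec a = \langle a_\xi : \xi < \kappa \rangle$ be a sequence of bounded subsets of $\kappa$. An ordinal $\delta \in \kappa \cap \cof(\nu)$ is \emph{approachable with respect to $\vec a$} if there is a cofinal set $A \subseteq \delta$ of order type $\nu$ such that $A \cap \zeta \in \{ a_\xi : \xi < \delta \}$ for all $\zeta < \delta$.
\end{definition}

A subset of $\kappa \cap \cof(\nu)$ is in $I[\kappa]$ iff for some $\vec a$, all but nonstationarily many of its elements are approachable with respect to $\vec a$. So $\MP(\kappa)$ says that for every $\vec a$, some club contains no approachable point of cofinality $\nu$. The following restriction is well known.

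\begin{lemma}\label{arithmetic}
If $\MP(\nu^+)$ holds, then $2^{<\nu} > \nu^+$.
\end{lemma}

\begin{proof}
Otherwise let $\vec a$ list all subsets of $\nu^+$ of size less than $\nu$. In any given club, choose an increasing sequence $\langle \delta_i : i < \nu \rangle$ such that $\{ \delta_j : j < i \}$ is listed before $\delta_i$. Its supremum is in the club and is approachable.
\end{proof}

For $X \subseteq \kappa$, let $\Tr(X)$ be the set of $\delta < \kappa$ of uncountable cofinality such that $X \cap \delta$ is stationary in $\delta$. An inaccessible cardinal $\kappa$ is \emph{greatly Mahlo}, or $\kappa^+$-Mahlo, if there is a proper normal $\kappa$-complete filter on $\kappa$ which contains the clubs and the set of inaccessibles and is closed under $\Tr$ (\cite{btw}). After forcing with a poset of size less than $\kappa$, such a filter generates a filter with the same properties.

We will use the following standard facts, where $\theta$ is regular and uncountable.
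\begin{enumerate}
\item[(F1)] A $\theta$-closed forcing preserves stationary subsets of $\theta$. By Easton's lemma, it also preserves the $\theta$-c.c.\ of ground model posets.
\item[(F2)] A finite product of $\theta$-Knaster posets is $\theta$-Knaster. If $\p \times \q$ is $\theta$-c.c., then $\p$ forces that $\q$ is $\theta$-c.c.
\item[(F3)] Let $\theta$ be inaccessible and $\gamma < \theta$. Among any $\theta$ many functions of size at most $\gamma$, with values in a fixed set of size less than $\theta$, there are $\theta$ many which pairwise agree on their common domains.
\item[(F4)] Let $M \subseteq M'$ be transitive models of \textsf{ZFC}, let $\p \in M$, and let $G \subseteq \p$ be generic over $M'$. Then every set of ordinals in $M' \cap M[G]$ is in $M$.
\end{enumerate}

The next lemma is also known; the argument goes back to \cite{mitchell72}.

\begin{lemma}\label{fresh}
Suppose that $\nu$ is regular, $\bC \times \bC$ is $\nu$-c.c., and $\cf(\delta) \ge \nu$. Then $\bC$ adds no new subset of $\delta$ whose intersection with each $\zeta < \delta$ is in the ground model.
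\end{lemma}

\begin{proof}
Suppose that $s$ forces that $\dot A$ is such a set. No extension of $s$ decides $\dot A$. So we can recursively choose an increasing sequence $\langle \zeta_i : i < \nu \rangle$ in $\delta$ and conditions $s_i^0, s_i^1 \le s$ which decide $\dot A \cap \zeta_i$ in the same way and decide $\dot A \cap \zeta_{i+1}$ in different ways. If $i < j$, then $s_j^0$ and $s_j^1$ give the same value to $\dot A \cap \zeta_{i+1}$. Hence the pairs $(s_i^0,s_i^1)$ form an antichain of size $\nu$.
\end{proof}

\section{Easton Conditions and Rules}

In this section we associate a forcing poset with an arbitrary $\nu$-complete ideal, and show that it cannot make a regular cardinal approachable.

\begin{notation}
For Sections 2--4, fix an infinite regular cardinal $\mu$ and a Mahlo cardinal $\nu > \mu$.
\end{notation}

\begin{definition}
For a set $U$, let $\bC(\mu,\nu,U)$, or briefly $\bC(U)$, be the poset of partial functions $s : U \times \nu \to 2$ such that for every regular $\gamma$ with $\mu \le \gamma \le \nu$,
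$$
|\dom(s) \cap (U \times \gamma)| < \gamma.
$$
The ordering is reverse inclusion.
\end{definition}

\begin{lemma}\label{easton}
The poset $\bC(U)$ is $\mu$-directed closed and $\nu$-Knaster. If $\delta$ is a Mahlo cardinal between $\mu$ and $\nu$, then $\bC(\mu,\nu,U)$ is the product of $\bC(\mu,\delta,U)$ and a $\delta$-closed poset.
\end{lemma}

\begin{proof}
Lower bounds are given by unions, and the factorization is obtained by splitting a condition along $U \times \delta$.

Consider conditions $\langle s_i : i < \nu \rangle$, and let $d_i := \bigcup_{j<i} \dom(s_j)$. There are stationarily many inaccessible $i > \mu$ such that $d_i \subseteq U \times i$. For each such $i$, the set $\dom(s_i) \cap d_i$ has size less than $i$, and hence is contained in $d_j$ for some $j < i$. By Fodor's lemma and the inaccessibility of $\nu$, the function $s_i \res d_i$ is the same for stationarily many $i$. If $i < i'$ are two of these indices, then $\dom(s_i) \subseteq d_{i'}$ and $s_{i'} \res d_{i'} \subseteq s_i$. So $s_i \cup s_{i'}$ is a condition.
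\end{proof}

\begin{notation}
Let $\mathcal F$ be the free Boolean algebra on generators $\{ v_\xi : \xi < \nu \}$. We call its elements \emph{rules}. For $\varphi \in \mathcal F$, $s \in \bC(U)$, and $u \in U$, let $\varphi[s,u]$ be the rule obtained from $\varphi$ by substituting $s(u,\xi)$ for $v_\xi$ whenever $(u,\xi) \in \dom(s)$.
\end{notation}

\begin{definition}
Let $J$ be a $\nu$-complete ideal on $U$, possibly improper, which contains all singletons. Let $\bT(J)$ be the poset of functions $\tau$ into $\mathcal F$ satisfying:
\begin{enumerate}
\item $\dom(\tau) \in J$;
\item the set $\supp(\tau) := \{ u \in \dom(\tau) : \tau(u) \ne 0 \}$ has size less than $\nu$.
\end{enumerate}
The ordering is reverse inclusion.

Let $\p(J)$ have the same underlying set as $\bC(U) \times \bT(J)$. Let $(s',\tau') \le (s,\tau)$ in $\p(J)$ if $s \subseteq s'$, $\dom(\tau) \subseteq \dom(\tau')$, and for all $u \in \dom(\tau)$,
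$$
\tau'(u)[s',u] = \tau(u)[s',u].
$$
\end{definition}

\begin{lemma}\label{projection}
The poset $\bT(J)$ is $\nu$-directed closed, and $\p(J)$ is $\mu$-directed closed. The identity map is a projection from $\bC(U) \times \bT(J)$ onto $\p(J)$.
\end{lemma}

\begin{proof}
In $\bT(J)$ we take unions. Given a directed family of fewer than $\mu$ conditions $(s_i,\tau_i)$ in $\p(J)$, let $s := \bigcup_i s_i$. For $u \in \bigcup_i \dom(\tau_i)$, let $\tau(u)$ be any one of the values $\tau_i(u)$. By directedness, the rules $\tau_i(u)[s,u]$ which are defined are all equal. So $(s,\tau)$ is a lower bound.

The identity map is order preserving. Suppose that $(s',\tau') \le (s,\tau)$ in $\p(J)$, and let
$$
\tau'' := \tau \cup \bigl( \tau' \res (\dom(\tau') \setminus \dom(\tau)) \bigr).
$$
Then $(s',\tau'')$ is below $(s,\tau)$ in the product and below $(s',\tau')$ in $\p(J)$.
\end{proof}

For $U_0 \subseteq U$, write $J \res U_0$ for the ideal $J \cap P(U_0)$ on $U_0$. If $U$ is the disjoint union of $U_0$ and $U_1$, then restriction of conditions gives an isomorphism
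$$
\p(J) \cong \p(J \res U_0) \times \p(J \res U_1).
$$
The posets $\bC(U)$ and $\bT(J)$ factor in the same way, and these factorizations commute with the projection. If $G$ is a filter on one of the three posets, we write $G \res U_0$ for the corresponding filter on the first factor.

The reason for using Easton supports appears in the next lemma. It moves all disagreement between two conditions into their first coordinates.

\begin{lemma}\label{mixing}
Suppose that $p_0, p_1 \le (s,\tau)$ in $\p(J)$. Then there are $\tau^* \supseteq \tau$ in $\bT(J)$ and $s_0^*, s_1^* \supseteq s$ in $\bC(U)$ such that $(s_i^*,\tau^*) \le p_i$ in $\p(J)$ for $i = 0,1$.
\end{lemma}

\begin{proof}
By Lemma \ref{projection}, we may assume that $p_i = (s_i,\tau_i)$ with $\tau \subseteq \tau_i$. Let
$$
a := \{ u \in \dom(\tau_0) \cap \dom(\tau_1) : \tau_0(u) \ne \tau_1(u) \}.
$$
Then $a$ is disjoint from $\dom(\tau)$. It is contained in $\supp(\tau_0) \cup \supp(\tau_1)$, so $|a| < \nu$. Fix $\xi < \nu$ such that $|a| \le \xi$ and $\dom(s_0) \cup \dom(s_1) \subseteq U \times \xi$.

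Define $\tau^*$ on $\dom(\tau_0) \cup \dom(\tau_1)$ as follows. Outside of $a$ it agrees with $\tau_0$ and $\tau_1$. For $u \in a$, let
$$
\tau^*(u) := (\neg v_\xi \wedge \tau_0(u)) \vee (v_\xi \wedge \tau_1(u)).
$$
Let $s_i^*$ be the extension of $s_i$ which has constant value $i$ on $a \times \{ \xi \}$. This is a condition, since the new points only affect the requirements for regular $\gamma > \xi$, and $|a| < \gamma$ for such $\gamma$. For $u \in a$ we have that $\tau^*(u)[s_i^*,u] = \tau_i(u)[s_i^*,u]$. Hence $(s_i^*,\tau^*) \le p_i$.
\end{proof}

In the next proposition all posets are those defined in $V$.

\begin{proposition}\label{approx}
Let $W$ be a generic extension of $V$, let $g \times h \subseteq \bC(U) \times \bT(J)$ be generic over $W$, and let $G$ be the induced generic filter on $\p(J)$. Assume that in $W[h]$, $\nu$ is regular and $\bC(U) \times \bC(U)$ is $\nu$-c.c. Let $\delta > \nu$ be regular in $W$. Then in $W[G]$ there is no cofinal subset of $\delta$ of order type $\nu$ all of whose proper initial segments are in $W$.
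\end{proposition}

\begin{proof}
Suppose that $A$ is such a set. Since $\nu$ is regular in $W[h][g]$, the cofinality of $\delta$ is $\nu$ in that model, and so is at least $\nu$ in $W[h]$. By Lemma \ref{fresh}, $A \in W[h]$.

Working in $W$, fix a $\p(J)$-name $\dot A$ and a $\bT(J)$-name $\dot A'$ for $A$. Fix $(s,\tau) \in g \times h$ which forces in the product that these two names have the same interpretation. We claim that in $\p(J)$, the condition $(s,\tau)$ decides the statement $\zeta \in \dot A$ for every $\zeta < \delta$.

If not, fix $\zeta$ and $p_0, p_1 \le (s,\tau)$ which decide it in opposite ways. Obtain $\tau^*$, $s_0^*$, and $s_1^*$ from Lemma \ref{mixing}. Extend $\tau^*$ to $\sigma \in \bT(J)$ which decides whether $\zeta \in \dot A'$. Both $(s_0^*,\sigma)$ and $(s_1^*,\sigma)$ are below $(s,\tau)$ in the product. They decide $\zeta \in \dot A'$ in the same way and $\zeta \in \dot A$ in opposite ways, which is a contradiction.

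By the claim, $A \in W$. This is impossible since $\delta$ is regular in $W$.
\end{proof}

\section{Side Conditions and Strong Genericity}

We now specify the ideal to which Section 2 will be applied.

\begin{notation}
For Sections 3 and 4, fix an inaccessible cardinal $\theta > \nu$, a set of ordinals $Y$, and a sequence $\vec B = \langle B_\beta : \beta \in Y \rangle$ of sets of inaccessible cardinals greater than $\nu$. Let
$$
U = U(Y,\theta) := \{ (\beta,\xi,\eta) : \beta \in Y, \ \xi < \eta < \theta \}.
$$
\end{notation}

The triple $(\beta,\xi,\eta)$ represents the possibility of deleting the interval $(\xi,\eta]$ from the club with index $\beta$.

\begin{definition}
A \emph{side condition} is a pair $(X,\delta)$ such that $X \subseteq Y$, $|X| \le \delta < \theta$, and $\delta \in B_\beta$ for all $\beta \in X$. For such a pair, let
$$
Z(X,\delta) := \{ (\beta,\xi,\eta) \in U : \beta \in X, \ \xi < \delta \le \eta \}.
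$$
A \emph{basic set} is a set of the form
$$
a \cup \bigcup \{ Z(X,\delta) : (X,\delta) \in \mathcal A \},
$$
where $a \subseteq U$, $\mathcal A$ is a set of side conditions, and $|a|, |\mathcal A| < \nu$. Let $J = J(\vec B,\theta)$ be the ideal of all subsets of basic sets.
\end{definition}

Write $\bT$ for $\bT(J)$. Call $\tau \in \bT$ \emph{basic} if its domain is a basic set. The basic conditions are dense, since we can extend a condition by zeros. Each is described by an object of size less than $\theta$. So the basic conditions are the same in any extension which adds no sequences of ordinals of length less than $\theta$, and for the purposes of forcing it does not matter in which of the two models we compute $\bT$.

\begin{lemma}\label{restriction}
Let $Y' \subseteq Y$ and let $\delta$ be inaccessible with $\nu < \delta < \theta$. Then
$$
J(\vec B,\theta) \res U(Y',\delta) = J(\vec B \res Y',\delta).
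$$
\end{lemma}

\begin{proof}
The intersection of $Z(X,\delta')$ with $U(Y',\delta)$ is empty if $\delta \le \delta'$. Otherwise it is the set $Z(X \cap Y',\delta')$ as defined from $\vec B \res Y'$ and $\delta$. Every side condition for $\vec B \res Y'$ and $\delta$ arises in this way.
\end{proof}

For the remainder of this section we make the following assumption.

\bigskip

\noindent \textbf{Assumption $(*)$}: There is a stationary set $B \subseteq \theta$ of inaccessible cardinals such that $B \setminus B_\beta$ is bounded in $\theta$ for all $\beta \in Y$.

\bigskip

Let $\chi$ be a sufficiently large regular cardinal. We say that $N \prec H(\chi)$ is \emph{suitable} if $\nu, \theta, \mathcal F, \vec B, B \in N$, $\delta := N \cap \theta$ is an element of $B$, $|N| = \delta$, and $N^{<\delta} \subseteq N$.

Every element of $H(\chi)$ belongs to a suitable model. Namely, take a continuous elementary chain $\langle N_i : i < \theta \rangle$ of models of size less than $\theta$ which contain the given objects and satisfy $P(N_i) \subseteq N_{i+1}$. For club many $\delta$ we have that $N_\delta \cap \theta = \delta = |N_\delta|$. For any such $\delta$ in $B$, $N_\delta$ is suitable.

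Following \cite{mitchell}, a condition $z$ is \emph{strongly $(N,\bT)$-generic} if every dense subset of $N \cap \bT$ is predense below $z$.

\begin{lemma}\label{strong}
Let $N$ be suitable, $\delta := N \cap \theta$, and $X := N \cap Y$. Then $(X,\delta)$ is a side condition. Let $z_N$ be the function with constant value $0$ on $Z(X,\delta)$. Then:
\begin{enumerate}
\item every $\rho \in N \cap \bT$ is contained in the condition $(\rho \res U(X,\delta)) \cup z_N$;
\item $z_N$ is strongly $(N,\bT)$-generic.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\beta \in X$, then $\sup(B \setminus B_\beta) \in N \cap \theta = \delta$. Since $\delta \in B$, it follows that $\delta \in B_\beta$. So $(X,\delta)$ is a side condition. Note that $\nu$ and $\mathcal F$ are subsets of $N$, and that $N \cap U = U(X,\delta)$ is disjoint from $Z(X,\delta)$.

(1) By elementarity, $\dom(\rho)$ is contained in a basic set given by some $a$ and $\mathcal A$ in $N$. The sets $a$, $\mathcal A$, and $\supp(\rho)$ have size less than $\nu$, so they are subsets of $N$. If $(X',\delta') \in \mathcal A$, then $|X'| \le \delta' < \delta$, so $X' \subseteq X$. A triple $(\beta,\xi,\eta)$ in $Z(X',\delta')$ is then in $U(X,\delta)$ if $\eta < \delta$, and in $Z(X,\delta)$ otherwise. Thus $\dom(\rho) \subseteq U(X,\delta) \cup Z(X,\delta)$, and $\rho$ has value $0$ outside of $U(X,\delta)$.

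(2) Let $\sigma \supseteq z_N$. Fix $a$ and $\mathcal A$ which give a basic set containing $\dom(\sigma)$. Let $d$ be the basic set given by $a \cap N$ and
$$
\{ (X' \cap N,\delta') : (X',\delta') \in \mathcal A, \ \delta' < \delta \}.
$$
Then $\dom(\sigma) \cap N \subseteq d$. Let $\bar \sigma$ be the function on $d$ which agrees with $\sigma$ on $\supp(\sigma) \cap N$ and has value $0$ elsewhere. Since $N^{<\delta} \subseteq N$, both $d$ and $\bar \sigma$ are in $N$. Also $\sigma \res U(X,\delta) \subseteq \bar \sigma$.

Given a dense subset of $N \cap \bT$, choose $\rho \supseteq \bar \sigma$ in it. Then $\rho$ and $\sigma$ do not disagree on $U(X,\delta)$. The rest of $\rho$ is contained in $z_N$ by (1). So $\rho \cup \sigma$ is a condition.
\end{proof}

\begin{proposition}\label{preservation}
Assume $(*)$, and let $h \subseteq \bT$ be generic over $V$. Then:
\begin{enumerate}
\item $\theta$ is regular in $V[h]$;
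\item if $x \in V[h]$ is a subset of $V$ of size less than $\theta$, then $x$ is covered by a set in $V$ of size less than $\theta$, and $x \in V[h \res U(X,\eta)]$ for some $\eta < \theta$ and some $X \in V$ with $X \subseteq Y$ and $|X| < \theta$;
\item every $\theta$-c.c.\ poset of $V$ is $\theta$-c.c.\ in $V[h]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\tau$ forces that $\dot f$ is a function from $\zeta < \theta$ into $V$. Choose a suitable $N$ containing $\tau$, $\zeta$, and $\dot f$, and let $X$ and $\delta$ be as in Lemma \ref{strong}. Then $\tau \cup z_N$ is a condition. Assume that it is in $h$. By strong genericity, each value of $\dot f$ is decided by a member of $h \cap N$. So the range of $\dot f^h$ is a subset of $N$, and $\dot f^h$ can be computed from $h \cap N$. By Lemma \ref{strong}(1), $h \cap N$ can be computed from $h \res U(X,\delta)$. Statements (1) and (2) follow by density.

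For (3), let $\bK$ be $\theta$-c.c., and suppose that $\tau$ forces that $\dot A$ is a maximal antichain of $\bK$. Choose a suitable $N$ containing $\tau$, $\bK$, and $\dot A$. Consider any $k \in \bK$ and any $\rho \le \tau$ in $N$. The set of $k' \in \bK$ which some extension of $\rho$ forces into $\dot A$ is predense in $\bK$. It has a predense subset of size less than $\theta$. By elementarity there is such a subset in $N$, and it is contained in $N$. Hence there are $k' \in N$ compatible with $k$ and $\rho' \le \rho$ in $N$ such that $\rho'$ forces that $k' \in \dot A$.

By strong genericity, $\tau \cup z_N$ forces that every $k \in \bK$ is compatible with a member of $\dot A \cap N$. So it forces that $\dot A \subseteq N$.
\end{proof}

\section{Adding Clubs}

In this section we assume that $Y$ is nonempty and that each $B_\beta$ is an unbounded subset of $\theta$. Let $G \subseteq \p(J)$ be generic over $V$. Let $E$ be the set of $u \in U$ such that $\tau(u)[s,u] = 1$ for some $(s,\tau) \in G$. Note that if $(s,\tau) \in G$ and $\tau(u) = 0$, then $u \notin E$. For $\beta \in Y$, define
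$$
D_\beta := \theta \setminus \bigcup \{ (\xi,\eta] : (\beta,\xi,\eta) \in E \}.
$$

\begin{lemma}\label{cofinal}
Suppose that $\delta \in \theta \setminus B_\beta$ and $\cf^V(\delta) \ge \nu$. Then the set $\{ \xi < \delta : (\beta,\xi,\delta) \in E \}$ is cofinal in $\delta$.
\end{lemma}

\begin{proof}
Let $(s,\tau)$ be a condition, and fix $a$ and $\mathcal A$ which give a basic set containing $\dom(\tau)$. Since $\cf(\delta) \ge \nu$, every large enough $\xi < \delta$ satisfies that $(\beta,\xi,\delta) \notin a$, and that $\delta' \le \xi$ whenever $(X',\delta') \in \mathcal A$ and $\delta' < \delta$. Fix such a $\xi$. If $(\beta,\xi,\delta) \in Z(X',\delta')$ for some $(X',\delta') \in \mathcal A$, then $\delta' = \delta$ and $\beta \in X'$, contradicting that $\delta \notin B_\beta$. So $(\beta,\xi,\delta) \notin \dom(\tau)$, and we can extend $\tau$ by giving this triple the value $1$.
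\end{proof}

\begin{proposition}\label{clubs}
The following statements hold in $V[G]$.
\begin{enumerate}
\item Each $D_\beta$ is closed and unbounded in $\theta$.
\item If $\delta \in D_\beta$ and $\cf^V(\delta) \ge \nu$, then $\delta \in B_\beta$.
\item There are no cardinals strictly between $\nu$ and $\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The complement of $D_\beta$ is open. Given $(s,\tau)$, let $\delta$ be any member of $B_\beta$ above the third coordinates of all triples in $\supp(\tau)$. We can extend $\tau$ to have value $0$ on all of $Z(\{\beta\},\delta)$, and this forces that $\delta \in D_\beta$.

(2) is immediate from Lemma \ref{cofinal}.

(3) It suffices to show that every $V$-regular $\gamma$ between $\nu$ and $\theta$ has cofinality at most $\nu$ in $V[G]$. Fix $\beta \in Y$, and let $\delta$ be the supremum of the first $\gamma$ many elements of $B_\beta$ above $\gamma$. In $V$, $\delta$ is singular of cofinality $\gamma$, so $\delta \notin B_\beta$. Let $A$ be the cofinal subset of $\delta$ given by Lemma \ref{cofinal}.

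For each $\delta' \in B_\beta \cap \delta$, by density there is $(s,\tau) \in G$ with $Z(\{\beta\},\delta') \subseteq \dom(\tau)$. Then $(\beta,\xi,\delta) \in \supp(\tau)$ for all $\xi \in A \cap \delta'$. So $A \cap \delta'$ has order type less than $\nu$. Hence $A$ has order type at most $\nu$.
\end{proof}

\section{Adding a Tower of Stationary Sets}

Iterating the operation $\Tr$ on a greatly Mahlo cardinal $\kappa$ produces a sequence of stationary sets of length $\kappa^+$. That is too short for us, since $\kappa^+$ will be collapsed. We add a longer sequence by a variation of Hechler's forcing for adding a tower.

In this section let $\nu < \kappa < \lambda$ be infinite cardinals, where $\kappa$ is greatly Mahlo.

\begin{definition}
A condition in $\bS = \bS(\nu,\kappa,\lambda)$ consists of an ordinal $\gamma_r < \kappa$, called its \emph{height}, and a function $r$ satisfying:
\begin{enumerate}
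\item $\dom(r)$ is a subset of $\lambda + 1$ of size less than $\kappa$;
\item each $r(\beta)$ is a set of inaccessible cardinals in the interval $(\nu,\gamma_r)$.
\end{enumerate}
Let $r' \le r$ if $\gamma_r \le \gamma_{r'}$, $\dom(r) \subseteq \dom(r')$, and:
\begin{enumerate}
\item[(a)] $r'(\beta) \cap \gamma_r = r(\beta)$ for all $\beta \in \dom(r)$;
\item[(b)] if $\beta < \alpha$ are in $\dom(r)$ and $\delta \in r'(\alpha) \setminus \gamma_r$, then $\delta \in r'(\beta)$ and $r'(\beta) \cap \delta$ is stationary in $\delta$.
\end{enumerate}
\end{definition}

A directed family of fewer than $\kappa$ conditions has a lower bound, obtained by taking the supremum of the heights and the union at each coordinate. So $\bS$ is $\kappa$-directed closed. If two conditions have the same height and agree on their common domain, then their union is below both.

For $\beta \le \lambda$, let $B_\beta$ be the union of the sets $r(\beta)$ for $r$ in the generic filter. Note that $B_\beta \cap \delta \in V$ for all $\delta < \kappa$.

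\begin{proposition}\label{tower}
The poset $\bS$ forces:
\begin{enumerate}
\item for all $\beta < \alpha \le \lambda$, every large enough element of $B_\alpha$ is in $B_\beta \cap \Tr(B_\beta)$;
\item for all $\alpha \le \lambda$, $B_\alpha$ is stationary in $\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) follows from (b), since any coordinate can be added to a condition with the value $\emptyset$.

(2) Let $F$ be a filter witnessing that $\kappa$ is greatly Mahlo. Let $\dot C$ be a name for a club, and let $r_0$ be a condition with $\alpha \in \dom(r_0)$. We define in $V$ a descending sequence $\langle r_i : i < \kappa \rangle$ with strictly increasing heights. At limit stages take the lower bound described above.

Suppose that $r_i$ is defined. If $i > \nu$ is inaccessible and $\gamma_{r_i} = i$, let $r_i'$ be the condition of height $i+1$ obtained by adding $i$ to $r_i(\beta)$ for exactly those $\beta \in \dom(r_i)$ such that
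$$
r_i(\beta') \textrm{ is stationary in } i \textrm{ for all } \beta' \in \dom(r_i) \cap \beta.
$$
These $\beta$ form an initial segment of $\dom(r_i)$, and so $r_i' \le r_i$. For all other $i$ let $r_i' := r_i$. Now choose $r_{i+1} \le r_i'$ of greater height which forces some particular ordinal $\epsilon_i > i$ into $\dot C$.

Let $d := \bigcup_i \dom(r_i)$, and fix a surjection $e : \kappa \to d$. For $\beta \in d$, let $b_\beta$ be the union of the sets $r_i(\beta)$. Let $C$ be a club of limit ordinals $i > \nu$ such that $\gamma_{r_i} = i$, $\dom(r_i) = e[i]$, and $\epsilon_j < i$ for all $j < i$. For $i \in C$, the condition $r_i$ forces that $i \in \dot C$.

We prove by induction on $\beta \in d$ that $b_\beta \in F$. By construction, $b_\beta$ contains every inaccessible $i \in C$ such that $\beta \in e[i]$ and
$$
i \in \Tr(b_{e(j)}) \textrm{ for all } j < i \textrm{ with } e(j) < \beta.
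$$
The set of such $i$ is in $F$ by the inductive hypothesis, the closure of $F$ under $\Tr$, and normality.

In particular, we can fix $i \in b_\alpha \cap C$. For large enough $j$, the condition $r_j$ forces that $i \in \dot B_\alpha \cap \dot C$.
\end{proof}

\section{The Product Forcing}

We now define the forcing poset of the Main Theorem and determine the cardinals of the extension. Fix $\mu = \kappa_0 < \kappa_1 < \cdots$ as in that theorem.

\begin{notation}
Let $\bL$ be the L\'evy collapse $\mathrm{Col}(\mu,<\kappa_1)$. For $n \ge 2$, let
$$
\bS_n := \bS(\kappa_{n-1},\kappa_n,\kappa_{n+1}), \quad
U_n := U(\kappa_{n+1},\kappa_n), \quad
\bC_n := \bC(\kappa_{n-2},\kappa_{n-1},U_n).
$$
In the extension by $\bS_n$, apply Sections 2--4 with $\kappa_{n-2}$, $\kappa_{n-1}$, $\kappa_n$, and $\kappa_{n+1}$ in the roles of $\mu$, $\nu$, $\theta$, and $Y$, and with the generic sequence $\langle B_\beta : \beta < \kappa_{n+1} \rangle$. Let $J_n$ be the resulting ideal on $U_n$, and let $\bT_n := \bT(J_n)$ and $\p_n := \p(J_n)$.
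\end{notation}

Since $\bS_n$ is $\kappa_n$-closed, it does not change $\bC_n$, and all basic conditions of $\bT_n$ are in $V$. The last set $B_{\kappa_{n+1}}$ of the tower witnesses assumption $(*)$.

\begin{definition}
Let $\bR_n$ be the dense subset of $\bS_n * \dot \bT_n$ consisting of the pairs $(r,\tau)$ such that $\tau \in V$ and $r$ forces that $\tau$ is a basic condition. Let $\q_n$ be the dense subset of $\bS_n * \dot \p_n$ consisting of the triples $(r,s,\tau)$ with $(r,\tau) \in \bR_n$ and $s \in \bC_n$. Using full support products, define
$$
\q := \bL \times \prod_{n \ge 2} \q_n, \qquad
\q^+ := \bL \times \prod_{n \ge 2} (\bC_n \times \bR_n).
$$
\end{definition}

A union of fewer than $\kappa_{n-1}$ basic sets is basic. So the proof of Lemma \ref{projection} shows that $\bR_n$ is $\kappa_{n-1}$-closed, that $\q$ is $\mu$-directed closed, and that the natural map from $\q^+$ to $\q$ is a projection.

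\begin{lemma}\label{knaster}
Let $\theta$ be inaccessible. Then $\bL$ is $\theta$-Knaster if $\kappa_1 \le \theta$, $\bC_m$ is $\theta$-Knaster if $\kappa_{m-1} \le \theta$, and $\bR_m$ is $\theta$-Knaster if $\kappa_m < \theta$.
\end{lemma}

\begin{proof}
The first statement is standard. The second follows from Lemma \ref{easton} and (F3). For the third, a condition $(r,\tau)$ consists of a height and two functions of size at most $\kappa_m$, with values in a fixed set of size $\kappa_m$. If two conditions have the same height and the corresponding functions agree on their common domains, then the coordinatewise union is a lower bound. Now apply (F3).
\end{proof}

For each $n \ge 1$ we can write $\q^+ = \bH_n \times \bR_n \times \bK_n$, where
$$
\bH_n := \prod_{m \ge n+2} \bC_m \times \prod_{m \ge n+1} \bR_m, \qquad
\bK_n := \bL \times \prod_{2 \le m \le n+1} \bC_m \times \prod_{2 \le m < n} \bR_m,
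$$
and $\bS_1$, $\bT_1$, and $\bR_1$ are trivial. The poset $\bH_n$ is $\kappa_n$-closed. The poset $\bK_n$ is $\kappa_n$-Knaster and has size $\kappa_{n+2}$.

\begin{notation}
Fix a generic filter $G^+$ on $\q^+$, and let $G$ be the induced generic filter on $\q$. Let $H_n$, $S_n$, $h_n$, $K_n$, and $G_n$ be the derived filters on $\bH_n$, $\bS_n$, $\bT_n$, $\bK_n$, and $\p_n$. Let $M_n := V[H_n][S_n]$, so that $V[G^+] = M_n[h_n][K_n]$.
\end{notation}

\begin{proposition}\label{cardinals}
Let $n \ge 1$. In $M_n[h_n]$, $\kappa_n$ is regular and $\bK_n \times \bK_n$ is $\kappa_n$-c.c. In both $V[G]$ and $V[G^+]$, $\kappa_n = \mu^{+n}$.
\end{proposition}

\begin{proof}
The model $M_n$ is an extension of $V$ by a $\kappa_n$-closed poset. So in $M_n$, $\kappa_n$ is inaccessible, and $\bK_n \times \bK_n$ is $\kappa_n$-c.c.\ by (F1) and (F2). This proves the first statement when $n = 1$. Let $n \ge 2$. As $\bH_n$ is still $\kappa_n$-closed in $V[S_n]$, the last set of the tower is stationary in $M_n$. So $(*)$ holds for $\bT_n$ in $M_n$, and we can apply Proposition \ref{preservation} there.

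It follows that every $\kappa_n$ is regular in $V[G^+]$, and hence in $V[G]$. The cardinal $\mu$ is preserved by closure. The cardinals between $\mu$ and $\kappa_1$ are collapsed by $\bL$. For $n \ge 2$, those between $\kappa_{n-1}$ and $\kappa_n$ are collapsed in $V[S_n][G_n]$ by Proposition \ref{clubs}.
\end{proof}

\begin{lemma}\label{names}
Let $n \ge 1$, $\zeta < \kappa_n$, and let $a \subseteq \zeta$ be in $V[G^+]$. Then there are sets $x \subseteq y \subseteq \zeta \times \bK_n$ satisfying:
\begin{enumerate}
\item $a = \{ \xi : \exists k \in K_n \ (\xi,k) \in x \}$;
\item $y \in V$ and $|y| < \kappa_n$;
\item if $n = 1$, then $x \in V$;
\item if $n \ge 2$, then $x \in M_n[h_n \res U(X,\eta)]$ for some $\eta < \kappa_n$ and some $X \subseteq \kappa_{n+1}$ in $V$ of size less than $\kappa_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\bK_n$ is $\kappa_n$-c.c.\ in $M_n[h_n]$, a nice name for $a$ provides a set $x \in M_n[h_n]$ of size less than $\kappa_n$ which satisfies (1). The rest follows from Proposition \ref{preservation}(2) applied in $M_n$, and the fact that $M_n$ and $V$ have the same sequences of ordinals of length less than $\kappa_n$.
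\end{proof}

\begin{proposition}\label{powers}
In $V[G]$, $2^{\kappa_{n-1}} \le \kappa_{n+2}$ for all $n \ge 1$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{names} with $\zeta = \kappa_{n-1}$. There are at most $\kappa_{n+2}$ choices for $y$, $X$, and $\eta$. In the model named in (3) or (4), $\kappa_n$ is inaccessible, since $\bT(J_n \res U(X,\eta))$ has size less than $\kappa_n$. So each choice leaves fewer than $\kappa_n$ possibilities for $x$. Thus the inequality holds in $V[G^+]$. It holds in $V[G]$ because $\kappa_{n+3}$ is the successor of $\kappa_{n+2}$ in both models.
\end{proof}

\section{The Approachability Ideal in the Extension}

It remains to prove Mitchell's property in $V[G]$. Fix $n \ge 2$, and write
$$
\nu := \kappa_{n-1}, \quad \kappa := \kappa_n, \quad \lambda := \kappa_{n+1}, \quad U := U_n.
$$
Let $B_\beta$ and $D_\beta$, for $\beta < \lambda$, be the stationary sets and the clubs added by $\q_n$.

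Consider a set $U_0 \subseteq U$ in $V[S_n]$, and let $U_1 := U \setminus U_0$. Over $V[S_n]$, the posets $\p_n$, $\bC_n$, and $\bT_n$ factor along this partition.

\begin{notation}
Let $W(U_0)$ be the extension of $V[S_n]$ by $G_n \res U_0$ together with the part of $G$ on the product of all factors of $\q$ other than $\q_n$. Let $W^+(U_0)$ be the extension of $V[S_n]$ by the part of $G^+$ on $\bC(U_0) \times \bT(J_n \res U_0)$ together with its part on the product of all factors of $\q^+$ other than $\bC_n \times \bR_n$.
\end{notation}

Here $\bC(U_i)$ abbreviates $\bC(\kappa_{n-2},\nu,U_i)$. Thus $V[G^+]$ is a generic extension of $W^+(U_0)$ by $\bC(U_1) \times \bT(J_n \res U_1)$, and the induced generic filter on $\p(J_n \res U_1)$ is $G_n \res U_1$. Moreover,
$$
W(U_0) \subseteq W^+(U_0) \quad \textrm{and} \quad V[G] = W(U_0)[G_n \res U_1].
$$
Both $W(U_0)$ and $W^+(U_0)$ increase with $U_0$. The next three lemmas prepare an application of Proposition \ref{approx} over $W^+(U_0)$.

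\begin{lemma}\label{capture}
Every bounded subset of $\kappa$ in $V[G]$ belongs to $W(U(X,\eta))$ for some $\eta < \kappa$ and some $X \subseteq \lambda$ in $V$ of size less than $\kappa$.
\end{lemma}

\begin{proof}
Given such a set $a$, fix $x$, $y$, $X$, and $\eta$ as in Lemma \ref{names}. Since $|y| < \kappa$, we can enlarge $X$ and $\eta$ so that for all $(\xi,k) \in y$, the $\bC_n$-coordinate of $k$ is in $\bC(U(X,\eta))$. Then $W^+(U(X,\eta))$ contains $x$ and can determine which of these conditions $k$ are in $K_n$. So $a \in W^+(U(X,\eta))$. As $a$ is also in $V[G]$, (F4) implies that $a \in W(U(X,\eta))$.
\end{proof}

\begin{lemma}\label{chain}
Let $U_0$ and $U_1$ be as above. In $W^+(U_0)[h_n \res U_1]$, $\nu$ is regular and $\bC(U_1) \times \bC(U_1)$ is $\nu$-c.c.
\end{lemma}

\begin{proof}
We use the factorization of $\q^+$ at $n-1$. Since $\bR_n$ is a factor of $\bH_{n-1}$, the model $M := M_{n-1}[h_{n-1}]$ contains $S_n$, $h_n$, and $U_0$. Since $\bC_n$ is a factor of $\bK_{n-1}$, in $M$ we can write $\bK_{n-1} = \bK' \times \bC(U_1)$. The model $W^+(U_0)[h_n \res U_1]$ is exactly the corresponding extension of $M$ by $\bK'$.

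By Proposition \ref{cardinals}, in $M$ the cardinal $\nu$ is regular and $\bK_{n-1} \times \bK_{n-1}$ is $\nu$-c.c. Hence $\bK' \times \bC(U_1) \times \bC(U_1)$ is $\nu$-c.c.\ in $M$, and we are done by (F2).
\end{proof}

\begin{lemma}\label{regular}
Let $\alpha < \lambda$. Suppose that in $V$, $\delta < \kappa$ is inaccessible and $B_\alpha \cap \delta$ is stationary in $\delta$. Let
$$
Y := \{ \beta < \alpha : \sup(B_\alpha \setminus B_\beta) < \delta \}.
$$
Then $\delta$ is regular in $W^+(U(Y,\delta))$.
\end{lemma}

\begin{proof}
Note that $Y \in V[S_n]$, and that $\delta$ is a Mahlo cardinal of $V$ above $\nu$. By Lemma \ref{easton}, $\bC_{n+1} = \bC(\nu,\kappa,U_{n+1})$ is the product of the $\delta$-Knaster poset $\bC(\nu,\delta,U_{n+1})$ and a $\delta$-closed poset. Let $M$ be the extension of $M_n$ by the part of $G^+$ on this $\delta$-closed poset. Let $\bK$ be obtained from $\bK_n$ by replacing the factor $\bC_{n+1}$ with $\bC(\nu,\delta,U_{n+1})$, and let $K$ be the part of $G^+$ on $\bK$. By Lemma \ref{knaster} and (F2), $\bK$ is $\delta$-Knaster in $V$.

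The model $M$ is an extension of $V$ by a $\delta$-closed poset. So in $M$, $\delta$ is inaccessible, $B_\alpha \cap \delta$ is stationary, and $\bK$ is $\delta$-c.c. By the definition of $Y$, the set $B_\alpha \cap \delta$ witnesses $(*)$ in $M$ for the sequence $\langle B_\beta : \beta \in Y \rangle$ and the cardinal $\delta$.

By Lemma \ref{restriction} and the remarks preceding it, $h := h_n \res U(Y,\delta)$ generates an $M$-generic filter on $\bT(J(\vec B \res Y,\delta))$. By Proposition \ref{preservation}, in $M[h]$ the cardinal $\delta$ is regular and $\bK$ is $\delta$-c.c. So $\delta$ is regular in $M[h][K]$. This model contains $W^+(U(Y,\delta))$.
\end{proof}

\begin{thm}\label{mp}
In $V[G]$, $\MP(\kappa)$ holds.
\end{thm}

\begin{proof}
Work in $V[G]$, and let $\vec a = \langle a_\xi : \xi < \kappa \rangle$ be a sequence of bounded subsets of $\kappa$. For each $\xi$, choose $X_\xi$ and $\eta_\xi$ as in Lemma \ref{capture} with $a_\xi \in W(U(X_\xi,\eta_\xi))$. Since $\lambda = \kappa^+$, we can fix $\alpha < \lambda$ such that $X_\xi \subseteq \alpha$ for all $\xi$. By Proposition \ref{tower}(1), there is a function $f : \kappa \to \kappa$ such that for all $\xi$,
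$$
\eta_\xi < f(\xi), \quad \textrm{and} \quad \sup(B_\alpha \setminus B_\beta) < f(\xi) \textrm{ for all } \beta \in X_\xi.
$$
By the same proposition, fix $\epsilon < \kappa$ such that for all $\delta \in B_{\alpha+1} \setminus \epsilon$, the set $B_\alpha \cap \delta$ is stationary in $\delta$ in $V$. Let $D$ be the club of all $\delta \in D_{\alpha+1} \setminus \epsilon$ which are closed under $f$.

Let $\delta \in D$ have cofinality $\nu$. We will show that $\delta$ is not approachable with respect to $\vec a$. The cofinality of $\delta$ in $V[S_n]$ is at least $\nu$, so $\delta \in B_{\alpha+1}$ by Proposition \ref{clubs}(2). Thus $\alpha$ and $\delta$ satisfy the hypotheses of Lemma \ref{regular}. Define $Y$ as in that lemma, and let
$$
U_0 := U(Y,\delta), \quad U_1 := U \setminus U_0, \quad W := W^+(U_0).
$$
Then $\delta > \nu$ is regular in $W$. For $\xi < \delta$ we have that $f(\xi) < \delta$, so $U(X_\xi,\eta_\xi) \subseteq U_0$, and therefore $a_\xi \in W$.

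Suppose that $A \in V[G]$ witnesses that $\delta$ is approachable. Then $A$ is a cofinal subset of $\delta$ of order type $\nu$ which lies in $W[G_n \res U_1]$, and all of its proper initial segments are in $W$. By Lemma \ref{chain}, Proposition \ref{approx} applies to the ideal $J_n \res U_1$ of $V[S_n]$ and the model $W$. It says that no such set exists.
\end{proof}

By Theorem \ref{mp} and Lemma \ref{arithmetic}, $2^{\kappa_m} \ge \kappa_{m+3}$ in $V[G]$ for all $m < \omega$. Together with Propositions \ref{cardinals} and \ref{powers}, this completes the proof of the Main Theorem.

\section{Consistency Strength and Other Cardinals}

The lower bound for $\MP(\omega_2)$ is due to Shelah; see \cite[Theorem 13]{weak}. We include a proof for an arbitrary successor of a regular uncountable cardinal.

\begin{proposition}\label{lower}
If $\nu$ is regular and uncountable and $\MP(\nu^+)$ holds, then $\kappa := \nu^+$ is greatly Mahlo in $L$.
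\end{proposition}

\begin{proof}
Let $F$ be the family of constructible $X \subseteq \kappa$ such that $D \cap \cof(\nu) \subseteq X$ for some club $D$. Then $F$ is a proper filter on $P(\kappa) \cap L$ which contains the constructible clubs. It is closed under intersections of constructible sequences of length less than $\kappa$, and under diagonal intersections of constructible sequences.

First we show that $F$ contains the set of regular cardinals of $L$ below $\kappa$. Let $\langle C_\delta \rangle$ be Jensen's global square sequence in $L$ (\cite{jensen}). So for each limit ordinal $\delta$ which is singular in $L$, $C_\delta$ is a club of $\delta$ of order type less than $\delta$, and $C_\xi = C_\delta \cap \xi$ for each limit point $\xi < \delta$ of $C_\delta$. For each $\epsilon \in \kappa \cap \cof(\nu)$, fix a cofinal set $d_\epsilon \subseteq \epsilon$ of order type $\nu$. Let $\vec a$ list the sets
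$$
\{ \gamma \in C_\xi \cap \zeta : \ot(C_\xi \cap \gamma) \in d_\epsilon \},
$$
where $\xi, \zeta, \epsilon < \kappa$. For club many $\delta$, all such sets with parameters below $\delta$ are listed before $\delta$. If such a $\delta$ has cofinality $\nu$ and is singular in $L$, then the set $\{ \gamma \in C_\delta : \ot(C_\delta \cap \gamma) \in d_{\ot(C_\delta)} \}$ witnesses that $\delta$ is approachable. So the claim follows from $\MP(\kappa)$. In particular, $\kappa$ is Mahlo in $L$, and $F$ contains the set of inaccessibles of $L$ below $\kappa$.

Secondly, let $X \in F$, as witnessed by $D$. We show that $\Tr^L(X) \in F$. Let $\vec a$ list the sets $y \cap D$, where $y$ is a bounded constructible subset of $\kappa$. Let $\delta$ be a limit point of $D$ of cofinality $\nu$ which is regular in $L$, and such that the sets with $y \in L_\delta$ are listed before $\delta$. Suppose that in $L$ there is a club $C \subseteq \delta$ disjoint from $X$. Then $C \cap D$ is a club of $\delta$ with no points of cofinality $\nu$, so it has order type $\nu$. By condensation, $C \cap \zeta \in L_\delta$ for all $\zeta < \delta$. Hence $\delta$ is approachable. By $\MP(\kappa)$, this happens only for nonstationarily many $\delta$.

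Now in $L$, close the clubs and the set of inaccessibles under $\Tr$ and the operations of a normal $\kappa$-complete filter. By induction, every set obtained is in $F$. So the resulting filter is proper.
\end{proof}

\begin{thm}\label{equi}
The following hold over \textsf{ZFC}.
\begin{enumerate}
\item The statement that $\MP(\omega_n)$ holds for all $2 \le n < \omega$ is equiconsistent with the existence of infinitely many greatly Mahlo cardinals.
\item The statement that $\MP(\mu^{++})$ holds for every infinite regular cardinal $\mu$ is equiconsistent with the existence of a proper class of greatly Mahlo cardinals.
\end{enumerate}
\end{thm}

\begin{proof}
The lower bounds follow from Proposition \ref{lower}, and the upper bound in (1) is the Main Theorem for $\mu = \omega$.

Assume that there is a proper class of greatly Mahlo cardinals. By passing to a rank initial segment if necessary, we may assume that no inaccessible cardinal is a limit of them. We define a full support iteration $\langle \bA_i : i \in On \rangle$ and an increasing continuous sequence of ordinals $\rho_i$, starting with $\rho_0 = 0$. Let $\mu_0 := \omega$, and for $i > 0$ let $\mu_i$ be $\rho_i^+$ as computed in $V^{\bA_i}$. Let $\kappa^i_1 < \kappa^i_2 < \cdots$ be the first $\omega$ many greatly Mahlo cardinals above $\rho_i$ and $|\bA_i|$, and let $\rho_{i+1}$ be their supremum. They are still greatly Mahlo in $V^{\bA_i}$. At stage $i$, force with the poset of the Main Theorem for $\mu_i$ and these cardinals.

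Since we use full supports, the part of the iteration from stage $i$ on is forced to be $\mu_i$-closed. As usual, it follows that the class extension satisfies \textsf{ZFC}. It also follows that $\mu_i$ remains regular, and that no subsets of $\kappa^i_n$ are added after stage $i$. So in the final model, $\kappa^i_n = \mu_i^{+n}$ for $n \ge 1$, and $\MP(\kappa^i_n)$ holds for $n \ge 2$. For $i > 0$, $\rho_i$ is a limit of greatly Mahlo cardinals of $V$, and hence is singular. Therefore the infinite regular cardinals of the final model are exactly the cardinals $\mu_i^{+n}$, for $n < \omega$.
\end{proof}

The construction also applies, one case at a time, to the regular cardinals $\nu$ which are not successors of regular cardinals.

\begin{proposition}\label{other}
Relative to infinitely many greatly Mahlo cardinals, it is consistent that $\MP(\nu^+)$ holds for a weakly inaccessible cardinal $\nu$. Relative to a supercompact cardinal with infinitely many greatly Mahlo cardinals above it, it is consistent that $\MP(\mu^{++})$ holds for a singular strong limit cardinal $\mu$.
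\end{proposition}

\begin{proof}
For the first statement, omit the factor $\bL$ from $\q$ and $\q^+$. It was used only to collapse the cardinals below $\kappa_1$, so we still have that $\kappa_1$ is regular, $\kappa_2 = \kappa_1^+$, and $\MP(\kappa_2)$ holds. Now $\q^+ = \bC_2 \times \bH_1$. By Lemma \ref{easton}, for each Mahlo $\delta$ between $\mu$ and $\kappa_1$, this is the product of a $\delta$-Knaster poset and a $\delta$-closed poset, and so it preserves $\delta$. Hence $\kappa_1$ remains a limit cardinal.

For the second statement, by Laver \cite{laver} we may assume that the supercompactness of $\mu$ is indestructible by $\mu$-directed closed forcing. Apply the Main Theorem to $\mu$, and then force with Prikry forcing at $\mu$. Gitik and Krueger (\cite{gk}) proved that after a $\mu$-centered forcing, where $\mu$ is regular, $I[\mu^{++}]$ is generated modulo clubs by the ideal $I[\mu^{++}]$ of the ground model. Prikry forcing is $\mu$-centered and does not change the class of ordinals of cofinality $\mu^+$. So it preserves $\MP(\mu^{++})$.
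\end{proof}

We do not know whether $\MP(\nu^+)$ can hold for all regular uncountable $\nu$ at once. By Lemma \ref{arithmetic}, in such a model the singular cardinal hypothesis would fail at every singular strong limit cardinal. So this would require much larger cardinals than those of Theorem \ref{equi}.

\end{document}
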